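\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\be}{\beta}
\newcommand{\te}{\theta}
\newcommand{\vt}{\vartheta}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\tr}{tr}

\title[The pointwise asymptotic mean value property]{The pointwise asymptotic mean value property\\ for the natural $p$-mean}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
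Let $\mu_p(\ve,u)(x)$ be the constant closest to $u$ in $L^p(B_\ve(x))$. Ishiwata, Magnanini and Wadade characterized $p$-harmonic functions in $\RR^N$ by the formula
$$
u(x)=\mu_p(\ve,u)(x)+o(\ve^2),
$$
understood in the viscosity sense. We prove that the formula holds in the classical sense at every point if $15/8\le p\le2$, in any dimension, and if $N=2$ and $1<p<\infty$. We also prove that it fails in that sense for every $p>2$ and $N\ge3$. The first result rests on a new regularity theorem: for $15/8\le p<2$, $p$-harmonic functions of any number of variables are of class $C^{2,\alpha}$, and their Hessian vanishes at critical points.
\end{abstract}

\maketitle

\section{Introduction and main theorems}

A harmonic function coincides with its average on every ball centered at the point under consideration. By a theorem of Blaschke and Privalov, a continuous function is already harmonic if, at each point, it coincides with that average up to an error $o(\ve^2)$, where $\ve$ is the radius. This is the prototype of an {\it asymptotic mean value property} (AMVP).

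Manfredi, Parviainen and Rossi \cite{MPR} found an (AMVP) for the {\it normalized $p$-Laplacian}
$$
\De_p^nu=\De u+(p-2)\,\De^n_\infty u,\qquad \De_\infty^nu=\frac{\na^2u\,\na u\cdot\na u}{|\na u|^2},
$$
by using a linear combination of the average, the maximum and the minimum of $u$ on $\overline{B_\ve(x)}$. Ishiwata, Magnanini and Wadade \cite{IMW} then introduced the {\it natural $p$-mean} $\mu_p(\ve,u)(x)$, which is the minimum point of
$$
\RR\ni\la\mapsto\|u-\la\|_{L^p(B_\ve(x))}.
$$
Their main theorem states that, for $1\le p\le\infty$, a continuous function is a viscosity solution of $\De^n_pu=0$ exactly when
\begin{equation}\label{amvp}
u(x)=\mu_p(\ve,u)(x)+o(\ve^2)\quad\mbox{as }\ve\to0
\end{equation}
holds {\it in the viscosity sense}. This means that the corresponding inequalities are required of the $C^2$ functions that touch $u$ with non-zero gradient. At a critical point of $u$, that requirement is empty.

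One would like to know when $u$ itself satisfies \eqref{amvp} at every point, as it does for $p=2$. For the mean of \cite{MPR}, the pointwise formula was proved in the plane by Lindqvist and Manfredi \cite{LM} for $1<p<9.52\ldots$, and by Arroyo and Llorente \cite{AL} for $1<p<\infty$; see \cite{dTL} for a related planar result. It is false for $p=\infty$ \cite{MPR}. In dimension $N\ge3$, Arroyo, Calder and Parviainen \cite{ACP} have recently disproved it, for both means, when $p>2$ is sufficiently close to $2$. For the mean of \cite{MPR} they also cover bounded intervals of exponents $p>2$ with computer assistance. We know of no positive result with $N\ge3$ and $p\ne2$.

Our main theorem gives one, on an explicit interval that does not depend on the dimension.

\begin{thm}\label{th:main}
Let $\Om\subseteq\RR^N$ be open, and suppose that
$$
N\ge2\ \mbox{ and }\ \tfrac{15}{8}\le p\le 2,\qquad\mbox{or}\qquad N=2\ \mbox{ and }\ 1<p<\infty.
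$$
Then these two conditions on $u\in C(\Om)$ are equivalent:
\begin{enumerate}[(i)]
\item $\De_p^nu=0$ in $\Om$ in the viscosity sense;
\item $\ve^{-2}\,[\mu_p(\ve,u)(x)-u(x)]\to0$ as $\ve\to0$, for every $x\in\Om$.
\end{enumerate}
\end{thm}

The planar case follows quickly from an expansion proved in \cite{AL}. In higher dimension we need the following result.

\begin{thm}\label{th:regularity}
Let $N\ge2$ and $15/8\le p<2$. There is $\alpha=\alpha(N,p)>0$ such that every viscosity solution of $\De_p^nu=0$ in $\Om\subseteq\RR^N$ belongs to $C^{2,\alpha}_{loc}(\Om)$. Moreover, $\na^2u=0$ wherever $\na u=0$.
\end{thm}

For $N=2$ the optimal regularity is known for all $p$, by the hodograph method of Iwaniec and Manfredi \cite{IM}. For $N\ge3$ the classical theory gives $C^{1,\alpha}$ \cite{Di,Le2}. The recent refinements of Lee and Lee \cite{LL} and Oh \cite{Oh} in these dimensions concern the H\"older exponent of the gradient for $p>2$, in a neighborhood of $2$ that depends on $N$. As far as we know, even the local boundedness of the Hessian was not known for any $p\neq2$ when $N\ge3$.

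For $N\ge3$, no exponent $p>2$ can be admitted in Theorem \ref{th:main}.

\begin{thm}\label{th:failure}
Let $N\ge3$ and $2<p<\infty$. There exist a viscosity solution of $\De^n_pu=0$ in $\RR^N$ and numbers $c>0$ and $\la\in(1,2)$ such that
$$
\mu_p(\ve,u)(0)=u(0)-c\,\ve^\la\quad\mbox{for every }\ve>0.
$$
\end{thm}

As in \cite{ACP}, the example is homogeneous and axially symmetric. The study of such solutions goes back to Krol' \cite{Kr}, and entire homogeneous solutions with an isolated critical point were constructed for all $p$ by Kauranen and Siltakoski \cite{KS}. Our contribution here is to determine the sign of the $p$-mean for every $p>2$.

The pointwise formula is also false for $p=1$ and $p=\infty$ (Remark \ref{rem:ends}). Hence, {\it in the plane, (i) and (ii) are equivalent precisely for $1<p<\infty$; for $N\ge3$ and $p\ge15/8$, they are equivalent precisely for $p\le2$.} We leave open the case $N\ge3$, $1<p<15/8$. The number $15/8$ comes from an elementary estimate, and we do not claim that it is optimal.

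\medskip

Theorem \ref{th:regularity} is derived by blow-up from a Liouville theorem, which in turn follows from a maximum principle for the two-point quotient
\begin{equation}\label{def-Q}
Q(x,y)=2\,\frac{u(y)-u(x)-\na u(x)\cdot(y-x)}{|y-x|^2+[u(x)-u(y)]^2/|\na u(x)|^2}.
\end{equation}
If $u(x)=u(y)$, then $|Q|/|\na u(x)|$ is the curvature of the sphere through $y$ tangent to the level surface at $x$. This is the quantity in Andrews' non-collapsing theorem for mean curvature flow \cite{An}, which inspired our choice. For $1<p<2$ we have $\De_p^n=(p-1)\De+(2-p)\De_1^n$. We treat $\De_1^n$ by tangential variations, as in \cite{An}, and $\De$ by the reflection method of \cite{LR,IL}. The second term in the denominator of $Q$ makes the two methods compatible: it forces the maximum of $Q$ to occur on a single level surface.

Section \ref{sec:properties} collects the known facts that we use. The Liouville theorem is proved in Section \ref{sec:liouville}, Theorems \ref{th:main} and \ref{th:regularity} in Section \ref{sec:singular}, and Theorem \ref{th:failure} in Section \ref{sec:degenerate}. An algebraic estimate is postponed to Section \ref{sec:computations}.

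\section{Properties of $p$-means and $p$-harmonic functions}\label{sec:properties}

The next proposition is contained in \cite[Sections 2 and 3]{IMW}.

\begin{prop}\label{prop:mean}
Let $1\le p\le\infty$, and write $\mu(u)=\mu_p(\ve,u)(x)$ for $u\in C(\overline{B_\ve(x)})$.
\begin{enumerate}[(i)]
\item If $u\le v$, then $\mu(u)\le\mu(v)$; also, $\mu(au+c)=a\,\mu(u)+c$ for $a,c\in\RR$. Hence $|\mu(u)-\mu(v)|\le\max|u-v|$.
\item For $1<p<\infty$, $\mu(u)$ is the zero of the strictly decreasing function $t\mapsto\int_{B_\ve(x)}|u-t|^{p-2}(u-t)\,dy$.
\item If $p<\infty$, $u$ is $C^2$ near $x$ and $\na u(x)\ne0$, then
$$
\mu_p(\ve,u)(x)=u(x)+\frac{\De_p^nu(x)}{2(N+p)}\,\ve^2+o(\ve^2).
$$
\end{enumerate}
\end{prop}

As in \cite{IMW}, viscosity solutions are defined through test functions with non-zero gradient at the contact point. For $1<p<\infty$ they coincide with the {\it $p$-harmonic functions}, that is, the continuous weak solutions of $\operatorname{div}(|\na u|^{p-2}\na u)=0$ \cite{JLM}. These are locally of class $C^{1,\alpha}$, and their gradient is locally bounded in terms of its $L^p$ norm \cite{Di,Le2}. They are real analytic in the open set
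$$
\cO=\{\na u\ne0\}
$$
(see \cite{Le1}). If $\na u$ is Lipschitz, then $\na^2u=0$ a.e.\ outside $\cO$.

\begin{lem}[Compactness]\label{lem:compact}
Let $u_n$ be $p$-harmonic in $B_{r_n}(0)$, with $r_n\to\infty$, $u_n(0)=0$, $|\na u_n(0)|=1$, and uniformly Lipschitz gradients. Then a subsequence converges to a $p$-harmonic function in $C^1_{loc}(\RR^N)$, and in $C^\infty$ near $0$.
\end{lem}

\begin{proof}
The first assertion follows from the Arzel\`a--Ascoli theorem. On a fixed ball about $0$ we have $|\na u_n|\ge1/2$. There, $\De_p^nu_n=0$ is a uniformly elliptic equation with uniformly Lipschitz coefficients, and Schauder estimates bound all derivatives on smaller balls.
\end{proof}

\section{A Liouville theorem for the singular case}\label{sec:liouville}

In this section $N\ge2$ and $15/8\le p<2$. We put
$$
m=p-1,\qquad \kappa=2-p,\qquad\mbox{so that}\quad 0<\kappa\le m/7,
$$
and $A(\nu)=I-\kappa\,\nu\otimes\nu$ for a unit vector $\nu$. The norm of a matrix is the Euclidean one.

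Until Theorem \ref{th:liouville}, we assume that {\it $u$ is $p$-harmonic in $\RR^N$, $\na u$ is Lipschitz, and $|Q(x,y)|\le1$ for $x\in\cO$ and $y\ne x$}. Then the function
$$
Z(x,y)=u(y)-u(x)-\na u(x)\cdot(y-x)-\frac{|y-x|^2}2-\frac{[u(x)-u(y)]^2}{2\,|\na u(x)|^2}
$$
is non-positive on $\cO\times\RR^N$. We shall show that $Q$ cannot take the value $1$, even in the limit $y\to x$.

The scaling $u\mapsto w^{-2}u(w\,\cdot)$ preserves our assumptions, as well as the values of $Q$ and of the second derivatives of $u$ and $Z$ at corresponding points. Therefore, when we compute at a given pair $(x,y)$, we may suppose that $|\na u(x)|=1$. We then write
\begin{gather*}
\nu=\na u(x),\quad \eta=\na u(y),\quad H=\na^2u(x),\quad S=I-H,\\
P=I-\nu\otimes\nu,\quad b=PH\nu,\quad h=y-x,\quad d=|h|,\quad U=u(x)-u(y),\\
\si=1+U,\quad j=1+U^2,\quad \ell=\si-j,\quad k=h-U^2\nu.
\end{gather*}
Letting $y\to x$ in $|Q|\le1$ gives
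\begin{equation}\label{hessian}
-(I+\nu\otimes\nu)\le H\le I+\nu\otimes\nu.
\end{equation}
Note that $\nu+h=k+j\nu$. Direct calculations give
\begin{equation}\label{first}
2Z=2-\si^2-|k+j\nu|^2,\qquad \na_xZ=Sk-\ell\nu,\qquad \na_yZ=\si\eta-k-j\nu,
\end{equation}
and, if $\eta\ne0$,
\begin{equation}\label{swap}
Z(x,y)+\si Z(y,x)=h\cdot\na_yZ(x,y)-\frac{Ud^2}2+\frac{U^2}2\Bigl(1-\frac{\si}{|\eta|^2}\Bigr).
\end{equation}
Let $F''[v,v']$ denote the second derivative of $t\mapsto F(x+tv,y+tv')$ at $0$. If $\eta\neq0$, then
\begin{equation}\label{second}
\begin{split}
Z''[v,v']={}&\si\,\bigl(\na^2u(y)v'\cdot v'-Hv\cdot v\bigr)-\na^3u(x)[v,v,k]\\
&-2Hv\cdot(v'-v)-|v'-v|^2\\
&-(\nu\cdot v-\eta\cdot v'-2U\,H\nu\cdot v)^2+U^2|Hv|^2.
\end{split}
\end{equation}

Suppose that $\si>0$ and $k\ne0$. Write $\si\eta=R\,\omega$, with $R\ge0$ and
$$
\omega=\cos\vt\,\nu+\sin\vt\,\tau,
$$
where $\tau$ is a unit vector orthogonal to $\nu$. Put $\tau'=\cos\vt\,\tau-\sin\vt\,\nu$ and $\gamma=S\tau\cdot\tau$; by \eqref{hessian}, $0\le\gamma\le2$. Complete $e_1=\nu$, $e_2=\tau$ to an orthonormal basis, and let $\cR$ be the reflection in the hyperplane $k^\perp$. For a parameter $\rho\in[-1,1]$ we define, at the pair $(x,y)$,
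$$
\cL F=m\sum_{i=1}^NF''[e_i,\cR e_i]+\kappa\Bigl(F''[\tau,\rho\tau']+(1-\rho^2)F''[0,\tau']+\sum_{i=3}^NF''[e_i,e_i]\Bigr).
$$
Then $\cL F\le0$ at a local maximum of $F$. Also, $\cL F=\tr(A(\nu)\na^2F)$ if $F$ depends only on $x$, and $\cL F=\tr(A(\omega)\na^2F)$ if $F$ depends only on $y$. Finally, we set $Y=-\nu\cdot k/|k|^2$ and $M=j^2-|k+j\nu|^2$, so that
\begin{equation}\label{def-M}
M=(2jY-1)|k|^2=2U+3U^2+U^4+2Z.
\end{equation}

\begin{lem}\label{lem:LZ}
If $\si>0$, $k\ne0$ and $\eta\neq0$, then $\cL Z=m\,T_1+\kappa\,T_2$, where
\begin{align}
T_1={}&4\ell Y-\frac{4\,k\cdot\na_xZ}{|k|^2}-\Bigl|\frac1\si\Bigl(\ell\nu-\frac{Mk}{|k|^2}-\cR\na_yZ\Bigr)-2UH\nu\Bigr|^2+U^2|H|^2,\label{T1}\\
T_2={}&2\Bigl(\rho-\frac{R^2}j\cos\vt\Bigr)S\tau\cdot\tau'-2\gamma\Bigl(1-\frac{R^2}j\Bigr)+U^2\bigl(|PHP|^2-3|b|^2\bigr)+E,\label{T2}
\end{align}
and $|E|\le C(1+R)|\na Z|$ for an absolute constant $C$.
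\end{lem}

\begin{proof}
We sum \eqref{second} over the pairs that define $\cL$. The first term disappears, by the equation at $x$ and at $y$. Differentiating the equation at $x$ in the direction $k$ shows that the third derivatives add up to $-2\kappa\,b\cdot Hk$; we include this term in $\kappa T_2$.

The remaining terms, summed over the pairs $[e_i,\cR e_i]$, give
$$
-4\,Sk\cdot k/|k|^2-|\nu-\cR\eta-2UH\nu|^2+U^2|H|^2.
$$
This is \eqref{T1}, by \eqref{first} and the identity $\cR(k+j\nu)=j\nu+Mk/|k|^2$.

For the other pairs we have $\nu\cdot v=\eta\cdot v'=0$. Hence
$$
T_2=2S\tau\cdot(\rho\tau'-\tau)-2\,b\cdot Hk+U^2\bigl(|HP|^2-4|b|^2\bigr).
$$
By \eqref{first}, $Hk=R\omega-\si\nu-\na_xZ-\na_yZ$, and so $-b\cdot Hk=R\sin\vt\,S\tau\cdot\nu+O(|\na Z|)$. Next,
$$
\rho\tau'-\tau+R\sin\vt\,\nu=\Bigl(\rho-\frac{R^2}j\cos\vt\Bigr)\tau'-\Bigl(1-\frac{R^2}j\Bigr)\tau-\frac{R\sin\vt}j\,(R\omega-j\nu).
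$$
Since $S\tau\cdot(R\omega-j\nu)=\tau\cdot(\na_xZ+S\na_yZ)$, we obtain \eqref{T2}.
\end{proof}

\begin{lem}\label{lem:zero}
If $x\in\cO$, $y\ne x$ and $Z(x,y)=0$, then
$$
u(x)=u(y)\qquad\mbox{and}\qquad\na^2u(x)\na u(x)=\na u(x).
$$
\end{lem}

\begin{proof}
The pair $(x,y)$ is a maximum point, so $\na Z=0$.

We first check that $\si>0$. Regard $\si$ as a function of $y$, with $x$ fixed. By \eqref{first} and $Z\le0$, it has no zeros in the ball $|\nu+h|^2<2$, and it equals $1$ at $h=0$. It is thus non-negative on the closure of that ball, which contains our point. If $\si=0$ there, then \eqref{first} gives both $|\nu+h|^2=2$ and $\nu+h=0$, which is absurd. Hence $\si>0$, $R^2=2-\si^2$, and $-1<U\le\sqrt2-1$.

\medskip

{\bf Case $U<0$.} Here $|\eta|^2=R^2/\si^2>1>\si$. Then \eqref{swap} gives $Z(y,x)>0$, a contradiction.

\medskip

{\bf Case $U>0$.} Here $R<1<j$, so that $k=R\omega-j\nu\ne0$. Suppose that $\eta\ne0$, and choose $\rho=R^2\cos\vt/j$. Since $j-R^2=2U\si$, we have $T_2\ge-4\gamma U\si/j-3U^2|b|^2$. As $\kappa\le m/7$, Lemma \ref{lem:algebra} gives $\cL Z\ge\frac6{77}\,mU>0$, a contradiction.

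If $\eta=0$, the same computation applies with a substitute for $\na^2u(y)$. Indeed, $Z$ is $C^{1,1}$ near $(x,y)$. By Jensen's lemma \cite[Lemma A.3]{CIL}, there are points $(x_n,y_n)\to(x,y)$, outside any prescribed null set, at which $\na^2Z\le o(1)I$. We may thus assume that $\na u$ is differentiable at $y_n$ and that $\tr(A(\omega_n)\na^2u(y_n))=0$ for a unit vector $\omega_n$. Along a subsequence, $\omega_n\to\omega$ and $\na^2u(y_n)\to X$. Then $\tr(A(\omega)X)=0$, and the form \eqref{second}, with $X$ in place of $\na^2u(y)$, is non-positive. The proof of Lemma \ref{lem:LZ}, with this $\omega$ and $R=0$, leads to the same contradiction.

\medskip

{\bf Case $U=0$.} Now $\si=j=R=1$, $k=h=\omega-\nu\ne0$, $Sk=0$ and $T_1=0$. The matrix $S$ is non-negative on $\nu^\perp$ by \eqref{hessian}, and $k\notin\nu^\perp$; hence $S\ge0$. Since $\tau+\tau'$ is a multiple of $k$, we have $S\tau\cdot\tau'=-\gamma$. The choice $\rho=-1$ gives
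$$
0\ge\cL Z=2\kappa\,(1+\cos\vt)\,\gamma.
$$
Thus either $k=-2\nu$, or $\gamma=0$ and so $S\tau=0$. In both cases, $Sk=0$ implies $S\nu=0$.
\end{proof}

To exclude the last case, we need information at approximate zeros of $Z$ that is uniform up to the diagonal.

\begin{lem}\label{lem:approx}
Consider a sequence of pairs $(x,y)$ and of numbers $\de\to0^+$ along which
$$
|\na u(x)|\to1,\quad 0<d\le C,\quad U=o(d),\quad |Z|\le C\de d^2,\quad|\na Z|\le C\de d.
$$
Then, for a constant $C'$ and far enough along the sequence:
\begin{enumerate}[(i)]
\item $Z(x,y)+(1+o(1))\,Z(y,x)=h\cdot\na_yZ-\frac12Ud^2+o(|U|+\de)\,d^2$;
\item $\sin\vt=O(d)$ and, for $\rho=\cos\vt$,
$$
\cL Z\ge m\,\bigl(2U-4\,h\cdot\na_xZ/d^2\bigr)-(C'd+o(1))(|U|+\de);
$$
\item $\cL Z\ge-C'\de$ for a suitable $\rho\in[-1,1]$.
\end{enumerate}
\end{lem}

\begin{proof}
Rescaling by factors that tend to $1$ does not affect the assertions, so let $|\na u(x)|=1$. By \eqref{first},
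\begin{equation}\label{jR}
j-R^2=2U\si+O(\de d),\qquad R\,|\sin\vt|=|P(h+\na_yZ)|=O(d).
\end{equation}
In particular, $R\to1$ and $1-\si/|\eta|^2=O(|U|+\de)$. Since $U^2=o(d^2)$, (i) follows from \eqref{swap}.

We have $|k|=d+O(U^2)$, and \eqref{def-M} gives
$$
\frac{M}{|k|^2}=\frac{2U}{d^2}+o(1),\qquad \frac{|M|}{|k|}\le\frac{2|U|}d+O(|U|+\de d).
$$
Therefore
$$
4\ell Y=\frac{2\ell}{j}\Bigl(1+\frac M{|k|^2}\Bigr)=2U+\frac{4U^2}{d^2}+o(|U|),
$$
while the squared norm subtracted in \eqref{T1} is at most $4U^2/d^2+o(|U|+\de)$. The terms $4U^2/d^2$ cancel, and
\begin{equation}\label{T1-approx}
T_1\ge2U-4\,h\cdot\na_xZ/d^2-o(|U|+\de).
\end{equation}
For $\rho=\cos\vt$, the first two terms in \eqref{T2} add up to $2(1-R^2/j)\,S\tau\cdot(\cos\vt\,\tau'-\tau)$, and $|\cos\vt\,\tau'-\tau|=|\sin\vt|$. Thus $T_2=O(d\,(|U|+\de))$, which proves (ii).

From (i) and $Z(y,x)\le0$ we get $U\ge-O(\de)$. If $R^2\ge j$, then also $U\le O(\de)$ by \eqref{jR}, and (iii) follows from (ii). If $R^2<j$, we take $\rho=R^2\cos\vt/j$. Since $\gamma\le2$, formulas \eqref{T2}, \eqref{jR} and \eqref{T1-approx} give
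$$
\cL Z\ge(2m-8\kappa)\,U-o(|U|)-O(\de).
$$
This implies (iii), because $2m>8\kappa$.
\end{proof}

\begin{lem}\label{lem:off}
We have $Z(x,y)<0$ for $x\in\cO$ and $y\ne x$.
\end{lem}

\begin{proof}
Suppose that $Z(x_0,y_0)=0$, with $y_0\ne x_0$ and $|\na u(x_0)|=1$. Let
$$
\Psi=\tfrac12|\na u|^2-u,\qquad\varphi(x,y)=\Psi(x)-\Psi(x_0)-|x-x_0|^4-|y-y_0|^4.
$$
By Lemma \ref{lem:zero}, $\na\Psi(x)=0$ whenever $Z(x,y)=0$ and $y\ne x$. Since $\Psi$ is analytic near $x_0$, the \L ojasiewicz inequality $|\Psi-\Psi(x_0)|^\te\le C|\na\Psi|$ holds there for some $\te\in(0,1)$ \cite{Lo}. Hence, in a small closed ball about $(x_0,y_0)$, the center is the only zero of $Z$ at which $\varphi\ge0$.

For $t>0$, let $(x,y)$ maximize $Z+t\varphi$ on that ball. Then $0\le-Z\le t\varphi$ at $(x,y)$, and so $(x,y)\to(x_0,y_0)$ as $t\to0$. Since $\varphi$, $\na\varphi$ and $U$ vanish at $(x_0,y_0)$, we have $|Z|+|\na Z|=o(t)$ and $U\to0$. Lemma \ref{lem:approx}(iii), with $\de=o(t)$, gives
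$$
t\,\cL\varphi\le-\cL Z\le o(t).
$$
However, $\cL\varphi$ tends to the value at $x_0$ of
$$
\tr(A(\nu)\na^2\Psi)=\tr(A(\nu)H^2)+2\kappa|b|^2\ge m\,|H\nu|^2=m,
$$
which is positive.
\end{proof}

\begin{lem}\label{lem:diagonal}
At every point of $\cO$ we have $H<I+\nu\otimes\nu$.
\end{lem}

\begin{proof}
Suppose that this fails at $0$, where $|\na u(0)|=1$. Let $e$ be any unit vector with $He\cdot e=1+(\nu\cdot e)^2$ at $0$. By \eqref{hessian}, $He=e+(\nu\cdot e)\nu$.

We claim that $s=\nu\cdot e$ vanishes. The function $Z(t_1e,t_2e)/(t_2-t_1)^2$ extends smoothly to a neighborhood of $(t_1,t_2)=(0,0)$, and has its maximum, zero, at that point. Its partial derivatives there give
$$
\tfrac13\,\partial_e^3u-\tfrac12\,s\,(1+s^2)+2s^3=0,\qquad \tfrac16\,\partial_e^3u-\tfrac12\,s\,(1+s^2)=0.
$$
Hence $s\,(1+5s^2)=0$, as claimed.

Fix $r>0$ with $\overline{B_{2r}(0)}\subset\cO$. For $t>0$, consider
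$$
Z(x,y)/d^2+t\,(d^{1/2}-|x|^2),\qquad |x|\le r,\quad0<d\le r.
$$
In the variables $(x,h/d,d)$, this function extends continuously to $d=0$, where it is non-positive. Its maximum $c$ is positive, since $Z(0,de)=O(d^3)$. At a maximum point we therefore have
$$
d>0,\qquad|x|^2<d^{1/2},\qquad Z/d^2\ge-t\,r^{1/2}.
$$
As $t\to0$, Lemma \ref{lem:off} forces $d\to0$, and hence $x\to0$. The claim applies to every limit of $h/d$, so that $U=o(d)$.

Thus, for small $t$, the function $\psi(x,y)=(c+t|x|^2)\,d^2-t\,d^{5/2}$ touches $Z$ from above at an interior point. At that point put $\la=c+t|x|^2$ and $\de=t\,d^{1/2}$. Then
$$
Z=(\la-\de)\,d^2,\qquad\na_yZ=\bigl(2\la-\tfrac52\de\bigr)h,\qquad\na_xZ=-\na_yZ+o(\de d).
$$
In particular $0<\la\le\de$, and Lemma \ref{lem:approx} applies.

Take $\rho=\cos\vt$. The weighted sum of $(v'-v)\otimes(v'-v)$ over the pairs that define $\cL$ is $4m\,h\otimes h/d^2+o(1)$. The derivatives of $|x|^2$ contribute $O(td)=o(\de)$ to $\cL\psi$. Hence
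$$
\cL Z\le\cL\psi=m\,(8\la-15\de)+o(\de),
$$
and Lemma \ref{lem:approx}(ii) gives
$$
2U+5\de\le o(|U|+\de).
$$
On the other hand, $Z(y,x)\le\psi(y,x)=(\la-\de+o(\de))\,d^2$, so that Lemma \ref{lem:approx}(i) gives
$$
U+\de\ge-o(|U|+\de).
$$
These two inequalities imply $|U|+\de=o(|U|+\de)$, which is absurd.
\end{proof}

\begin{thm}[Liouville property]\label{th:liouville}
Let $N\ge2$ and $15/8\le p<2$. A $p$-harmonic function in $\RR^N$ with Lipschitz gradient is affine.
\end{thm}

\begin{proof}
If $u$ is not affine, then $\sup|Q|$ is finite and positive. After multiplying $u$ by a constant, we have $|Q|\le1$ and $Q(x_n,y_n)\to1$ for some $x_n\in\cO$ and $y_n\neq x_n$. Put $w_n=|\na u(x_n)|$ and
$$
u_n(z)=\frac{u(x_n+w_nz)-u(x_n)}{w_n^2},\qquad h_n=\frac{y_n-x_n}{w_n}.
$$
If $Q(x_n,y_n)\ge1/2$, then $|h_n|^2+u_n(h_n)^2\le4\,(|h_n|+|u_n(h_n)|)$. So the vectors $h_n$ are bounded, and we may assume that $h_n\to h$ and that $u_n$ converges as in Lemma \ref{lem:compact}. The limit satisfies the standing assumptions of this section.

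If $h\ne0$, then $Z(0,h)=0$ for the limit, against Lemma \ref{lem:off}. If $h=0$, Taylor's formula gives $He\cdot e=1+(\nu\cdot e)^2$ at $0$ for any limit $e$ of $h_n/|h_n|$, against Lemma \ref{lem:diagonal}.
\end{proof}

\section{The (AMVP) for the singular and the planar case}\label{sec:singular}

We begin with a local form of Theorem \ref{th:liouville}.

\begin{lem}\label{lem:decay}
Let $N\ge2$ and $15/8\le p<2$. There is $\te=\te(N,p)\in(0,1)$ with the following property. If $u\in C^{1,1}(B_r(x))$ is $p$-harmonic, $|\na^2u|\le K$ a.e., and $0<|\na u(x)|\le\te Kr$, then $|\na^2u(x)|\le K/4$.
\end{lem}

\begin{proof}
Otherwise, take a counterexample for each $\te=1/n$, put $w=|\na u(x)|$, and consider $u_n(z)=Kw^{-2}[u(x+wz/K)-u(x)]$ in $B_n(0)$. We have $|\na u_n(0)|=1$, $|\na^2u_n|\le1$ and $|\na^2u_n(0)|>1/4$. The limit given by Lemma \ref{lem:compact} contradicts Theorem \ref{th:liouville}.
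\end{proof}

\begin{proof}[Proof of Theorem \ref{th:regularity}]
{\bf Boundedness of the Hessian.} Let $v$ be $p$-harmonic and without critical points near $\overline{B_r(0)}$. We claim that
\begin{equation}\label{apriori}
\max_{|x|\le r}\,(r-|x|)\,|\na^2v(x)|\le\te^{-1}\max_{|x|\le r}|\na v(x)|.
\end{equation}
Suppose that the left-hand side is positive and is attained at $x$, and let $s=(r-|x|)/2$. Then $|\na^2v|\le K=2|\na^2v(x)|$ in $B_s(x)$. Lemma \ref{lem:decay} forces $|\na v(x)|>\te Ks$, which gives \eqref{apriori}.

Now let $u$ be $p$-harmonic in $\Om$, and let $B$ be a ball with $\overline B\subset\Om$. Let $u_\de$ minimize $\int_B(\de^2+|\na v|^2)^{p/2}dx$ in $u+W^{1,p}_0(B)$. As $\de\to0^+$, $u_\de$ converges to $u$ weakly in $W^{1,p}(B)$, by lower semicontinuity and the uniqueness of the minimizer. We use the device of adding a variable (see for instance \cite[Lemma 2.3]{Oh}). The functions $u_\de(x)+\de\,x_{N+1}$ are $p$-harmonic in $B\times\RR$ and have no critical points, and their gradients are locally bounded, uniformly in $\de$. By \eqref{apriori} in dimension $N+1$, so are their Hessians. Hence $u\in C^{1,1}_{loc}(\Om)$.

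\medskip

{\bf Continuity of the Hessian.} After a translation and a scaling, we may assume that $|\na u|\le1$ and $|\na^2u|\le1$ in $B_2(0)$. Fix $x\in B_1(0)\cap\cO$, and let $K_n=4^{-n}$ and $r_n=(\te/4)^n$. Suppose that
$$
|\na^2u|\le K_n\ \mbox{ a.e. in }B_{r_n}(x)\qquad\mbox{and}\qquad|\na u(x)|\le K_nr_{n+1}.
$$
Then $|\na u(y)|\le\te K_nr_n/2$ for $y\in B_{r_{n+1}}(x)$. Lemma \ref{lem:decay}, applied in $B_{r_n/2}(y)$ when $y\in\cO$, gives $|\na^2u|\le K_{n+1}$ a.e.\ in $B_{r_{n+1}}(x)$. By induction, $|\na^2u(x)|\le K_n$ for the first $n\ge0$ such that $|\na u(x)|>K_nr_{n+1}$. Thus
\begin{equation}\label{power}
|\na^2u|\le C\,|\na u|^\be\quad\mbox{in }B_1(0)\cap\cO,\qquad\be=\frac{\log4}{\log(16/\te)}<1.
\end{equation}
Therefore the weak Hessian, taken to be zero on the critical set, is continuous, and $u\in C^2$.

Rescaled Schauder estimates on the ball about $x$ of radius $|\na u(x)|/2$ give $|\na^3u(x)|\le C/|\na u(x)|$. Let $x,y\in B_{1/2}(0)$ and $d=|x-y|>0$. If $|\na u|\ge d^{1/2}$ on the segment from $x$ to $y$, then $|\na^2u(x)-\na^2u(y)|\le Cd^{1/2}$. If not, $|\na u|\le2d^{1/2}$ at both points, and \eqref{power} bounds that difference by $Cd^{\be/2}$. So we can take $\alpha=\be/2$.
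\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Assume (ii), and let $\phi\in C^2$ touch $u$ from below at $x$, with $\na\phi(x)\ne0$. By monotonicity, $\mu_p(\ve,\phi)(x)\le\phi(x)+o(\ve^2)$, and Proposition \ref{prop:mean}(iii) gives $\De_p^n\phi(x)\le0$. Contact from above is symmetric, so (i) holds.

Assume (i). At the points of $\cO$, (ii) follows from Proposition \ref{prop:mean}(iii), and the case $p=2$ is classical. So let $p\neq2$, and let $0$ be a critical point with $u(0)=0$.

\medskip

{\bf Case $15/8\le p<2$.} By Theorem \ref{th:regularity}, $u(y)=O(|y|^{2+\alpha})$. Proposition \ref{prop:mean}(i) gives $\mu_p(\ve,u)(0)=O(\ve^{2+\alpha})$.

\medskip

{\bf Case $N=2$.} We may assume that $u$ is not constant near $0$. By \cite[Proposition 4.1 and Lemma 5.2]{AL}, $u(z)=v(z)+O(|z|^q)$ for some $q>2$. Here $v=V\circ\mathcal A^{-1}$, where $\mathcal A$ is a bijection of $\mathbb C$ and
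\begin{align*}
\mathcal A(re^{i\te})&=r^\la e^{-in\te}\bigl(c_1e^{i(n+1)\te}+c_2e^{-i(n+1)\te}\bigr),\\
V(re^{i\te})&=r^{n+\la}\operatorname{Re}\bigl(c_3e^{i(n+1)\te}\bigr),
\end{align*}
for an integer $n\ge1$, a number $\la>0$ and complex constants $c_1,c_2,c_3$. For $\zeta=e^{i\pi/(n+1)}$ we have $\mathcal A(\zeta\xi)=\zeta\mathcal A(\xi)$ and $V(\zeta\xi)=-V(\xi)$, so that $v(\zeta z)=-v(z)$. The $p$-mean is odd and invariant under rotations. Hence $\mu_p(\ve,v)(0)=0$ and, by Proposition \ref{prop:mean}(i), $\mu_p(\ve,u)(0)=O(\ve^q)$.
\end{proof}

\begin{rem}\label{rem:ends}
For $p=1$ and $p=\infty$, (i) does not imply (ii) in any dimension $N\ge2$. For $p=1$, the function $u=x_1^2$ is a viscosity solution, and its median on $B_\ve(0)$ is a positive multiple of $\ve^2$. For $p=\infty$, the natural mean is that of \cite{MPR}, where it is shown that Aronsson's solution $|x_1|^{4/3}-|x_2|^{4/3}$ violates (ii) at $(1,0)$. Adding variables does not change its maximum and minimum on balls.
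\end{rem}

\section{The (AMVP) for the degenerate case}\label{sec:degenerate}

Here $2<p<\infty$ and $m=p-1>1$. In $\RR^3$, let $r=|x|$, let $\te$ be the polar angle, and let $e_r$, $e_\te$ be the associated unit vectors. We look for $u$ such that
\begin{equation}\label{ansatz}
u=\frac{r^\la}{\la}\,w\cos\be,\qquad\na u=r^{\la-1}w\,(\cos\be\,e_r-\sin\be\,e_\te),
\end{equation}
where $w>0$ and $\be$ are functions of $\te$. Put
$$
\Lambda=m(\la-1)+2,\qquad D=\cos^2\be+m\sin^2\be,\qquad J=w^m\sin\be\,\sin\te.
$$
The two formulas in \eqref{ansatz} are compatible, and $u$ is $p$-harmonic, if
\begin{equation}\label{flux}
(w\cos\be)'=-\la\,w\sin\be,\qquad J'=\Lambda\,w^m\cos\be\,\sin\te.
\end{equation}
Solving for $\be'$ and $w'$, we obtain the equivalent system
\begin{align}
D\,\be'&=\Lambda\cos^2\be+m\la\sin^2\be-\cot\te\,\sin\be\cos\be,\label{beta}\\
D\,w'/w&=(\Lambda-\la)\sin\be\cos\be-\cot\te\,\sin^2\be.\label{w}
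\end{align}

\begin{lem}\label{lem:shoot}
For some $\la\in(1,2)$, equation \eqref{beta} has a smooth solution on $[0,\pi/2]$ with $\be(0)=0$, $\be(\pi/2)=\pi$ and $\be'>0$.
\end{lem}

\begin{proof}
Introduce a time variable by $\dot\te=\sin\te$. Then \eqref{beta} becomes a smooth autonomous system for $(\te,\be)$, whose linearization at the origin is $\dot\te=\te$, $\dot\be=\Lambda\te-\be$. The unstable manifold of this saddle is the graph of a solution $\be_\la$ with $\be_\la(0)=0$ and $\be_\la'(0)=\Lambda/2$. This solution extends to $[0,\pi/2]$ and depends continuously on $\la$. For $\la=1$ we have $\be_1=\te$.

For $\la=2$, the substitution $\be=\te+\chi$ turns \eqref{beta} into
\begin{equation}\label{chi}
D\,\chi'=m-\frac{\cos(\te+\chi)\,\sin\chi}{\sin\te}.
\end{equation}
Let $a=m/p$, $\chi_*=\arctan(a\tan\te)$ and $W=\cos^2\te+a^2\sin^2\te$, so that $\chi_*'=a/W$. At $\chi_*$, the right-hand side of \eqref{chi} equals
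$$
\frac{(m-a)\cos^2\te+p\,a^2\sin^2\te}{W}=\frac{m\,a}W=m\,\chi_*'.
$$
Since $D\le m$, the function $\be_*=\te+\chi_*$ is a subsolution of \eqref{beta}. Also, $\be_*'(0)=1+m/p<1+m/2=\be_2'(0)$. So $\be_2>\be_*$ for small $\te>0$, and then on all of $(0,\pi/2]$ by Gronwall's lemma. Thus $\be_1(\pi/2)<\pi<\be_2(\pi/2)$, and $\be_\la(\pi/2)=\pi$ for some $\la\in(1,2)$.

At a first zero of $\be'$, equation \eqref{beta} would give $\sin\be\cos\be>0$, and then $D\be''=\sin\be\cos\be/\sin^2\te>0$. This is impossible, so $\be'>0$.
\end{proof}

Fix these $\la$ and $\be$. The right-hand side of \eqref{w} is smooth on $[0,\pi/2]$, and we let $w$ be the solution with $w(0)=1$.

\begin{lem}\label{lem:sign}
The function $f=w\cos\be$ satisfies $\int_0^{\pi/2}|f|^{p-2}f\,\sin\te\,d\te<0$.
\end{lem}

\begin{proof}
We regard $J$ and $v=\be'$ as functions of $\be\in[0,\pi]$. The function $J$ is positive in the interior and zero at the endpoints, and $d(\log J)/d\be=\Lambda\cot\be/v$ by \eqref{flux}. Let $0<\be<\pi/2$. The sign of the last term in \eqref{beta} shows that $v(\be)<v(\pi-\be)$. Hence
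$$
\frac{d}{d\be}\log\frac{J(\be)}{J(\pi-\be)}=\Lambda\cot\be\,\Bigl(\frac1{v(\be)}-\frac1{v(\pi-\be)}\Bigr)>0.
$$
The quotient equals $1$ at $\pi/2$, so $J(\be)<J(\pi-\be)$. By \eqref{flux} and an integration by parts,
\begin{multline*}
\Lambda\int_0^{\pi/2}|f|^{p-2}f\sin\te\,d\te=\int_0^\pi|\cos\be|^{p-2}\,\frac{dJ}{d\be}\,d\be\\
=(p-2)\int_0^{\pi/2}\cos^{p-3}\be\,\sin\be\,\bigl[J(\be)-J(\pi-\be)\bigr]\,d\be,
\end{multline*}
and the last integral is negative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:failure}]
Define $u$ by \eqref{ansatz} for $x_3\ge0$, and extend it evenly in $x_3$. Since $\la>1$ and $\sin\be$ vanishes at $\te=0$ and $\te=\pi/2$, we have $u\in C^1(\RR^3)$. The field $|\na u|^{p-2}\na u$ is continuous, and it is divergence free outside a line and a plane. Hence $u$ is $p$-harmonic in $\RR^3$, and also in $\RR^N$ as a function of the first three variables.

The integral of $|u|^{p-2}u$ over the unit ball of $\RR^N$ is a positive multiple of the integral in Lemma \ref{lem:sign}. By Proposition \ref{prop:mean}(ii), $c=-\mu_p(1,u)(0)$ is positive. By homogeneity, $\mu_p(\ve,u)(0)=-c\,\ve^\la$.
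\end{proof}

\section{A useful inequality}\label{sec:computations}

It remains to prove the estimate used in Lemma \ref{lem:zero}. We keep the notation of Section \ref{sec:liouville}.

\begin{lem}\label{lem:algebra}
Suppose that \eqref{hessian} holds, that $Z=0$ and $\na Z=0$ in \eqref{first}, and that $0<U\le\sqrt2-1$. Then the expression $T_1$ in \eqref{T1} satisfies
$$
\mathcal E:=\frac{T_1}U-\frac17\Bigl(\frac{4\gamma\si}j+3U|b|^2\Bigr)\ge\frac6{77}.
$$
\end{lem}

\begin{proof}
The assumptions give $Sk=\ell\nu$, $k=R\omega-j\nu$, $R^2=1-2U-U^2$ and
$$
M=j^2-R^2=2U+3U^2+U^4=(2jY-1)|k|^2.
$$
In particular, $2jY>1$. Put $a=H\nu\cdot\nu$ and $V=\ell\nu-Mk/|k|^2$. Then
$$
|V|^2=\ell^2-M+2\si MY,\qquad V\cdot H\nu=\ell\,(a-1)+(M+2j\ell)\,Y.
$$
We insert these in \eqref{T1}, and set
$$
g=\frac{1-U}{1+U},\qquad c=\frac{5+3U^2-2U^3}{1+U}.
$$
The result is
$$
\frac{T_1}U=2-\frac{2U}{\si^2}+U\,\bigl[\,2cY+4g\,(a-1)+|PHP|^2-2|b|^2-3a^2\,\bigr].
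$$
Consequently,
\begin{equation}\label{E1}
\mathcal E\ge2-\frac{2U}{\si^2}+2UcY-\frac{4\gamma\si}{7j}-UG,\qquad G=4g\,(1-a)+3a^2+\frac{17}7\,|b|^2.
\end{equation}

\medskip

{\bf Constraints on $H$.} Let
$$
s=-\frac{\ell}{\nu\cdot k}=\frac{2j\ell}M\Bigl(1-\frac1{2jY}\Bigr),\qquad\widetilde S=S+s\,\nu\otimes\nu.
$$
Since $M-2Uj\si=U^2R^2\ge0$, we have $2j\ell/M\le g$, and so
\begin{equation}\label{s}
0\le s\le g\,\min(1,\,2jY-1).
\end{equation}
The matrix $\widetilde S$ is non-negative on $\nu^\perp$ and annihilates $k\notin\nu^\perp$. Together with \eqref{hessian}, this gives
$$
0\le\widetilde S\le\Phi:=2P+(3+s)\,\nu\otimes\nu.
$$
Let $B=\Phi^{-1/2}\widetilde S\,\Phi^{-1/2}$ and $z=B\nu\cdot\nu$, so that $0\le B\le I$ and $0\le z\le1$. We have
\begin{equation}\label{constraints}
a=1-3z+s\,(1-z),\qquad|b|^2\le2\,(3+s)\,z\,(1-z),\qquad\gamma\le2\,(1-z).
\end{equation}
Indeed, the first relation restates the definition of $z$, and the second is $|B\nu|^2\le z$. For the third, the quadratic form of $B$ is singular on the plane of $\nu$ and $\tau$, so its trace $z+\gamma/2$ on that plane is at most $1$.

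From $\widetilde Sk=0$ we also get $(3+s)\,z\,(j-R\cos\vt)^2=\gamma R^2\sin^2\vt$. Since
$$
(j-R\cos\vt)^2-M\sin^2\vt=(j\cos\vt-R)^2\ge0,
$$
it follows that $3Mz\le\gamma R^2\le2(1-z)R^2$. Hence
\begin{equation}\label{Uz}
Uz\le\frac{2UR^2}{3M+2R^2}\le\frac{2U(1-2U)}{2+2U+7U^2}\le\frac1{11},
\end{equation}
where the last inequality amounts to $51U^2-20U+2\ge0$.

\medskip

{\bf Conclusion.} By \eqref{constraints} and $s\le g$,
\begin{align*}
G&\le3+\Bigl(12g-\frac{24}7\Bigr)z+\frac{87}7z^2+s\,(1-z)\Bigl[6-4g+3s\,(1-z)-\frac{92}7z\Bigr]\\
&\le3+\Bigl(12g-\frac{24}7\Bigr)z+\frac{87}7z^2+s\,(6-g).
\end{align*}
We have $\si^2j\,g\,(6-g)=5+2U-2U^2+2U^3-7U^4\le5\si\le\si^2c$. Thus \eqref{s} gives $s\,(6-g)\le2cY-c/j$. Moreover,
$$
\si^2j\,\Bigl(\frac cj-\frac2{\si^2}-3+2U\Bigr)=U-U^2-U^3-U^4+2U^5\ge0.
$$
Inserting these bounds in \eqref{E1}, we find
$$
\mathcal E\ge2-2U^2-\Bigl(12g-\frac{24}7\Bigr)Uz-\frac{87}7\,Uz^2-\frac{8\si}{7j}\,(1-z).
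$$
Since $g\ge\sqrt2-1>2/7$ and $87/77<8/7\le8\si/(7j)$, inequality \eqref{Uz} yields
$$
\mathcal E\ge2-2U^2-\frac{12}{11}\,g+\frac{24}{77}-\frac{8\si}{7j}.
$$
Finally, $g\le1-\frac75U$ and $\si/j\le1+U-U^2$. Therefore
$$
\mathcal E\ge\frac6{77}+U\Bigl(\frac{148}{385}-\frac67\,U\Bigr),
$$
and the last term is positive for $0<U\le\sqrt2-1$.
\end{proof}

\end{document}
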